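\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{anysize}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Asymptotically sharp Tverberg counterexamples by splitting fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $r$ that is not a prime power we construct a continuous map to $\R^d$ from a simplex of dimension $rd-O(r\sqrt d)$ under which no $r$ pairwise disjoint faces have a common image point. This proves, up to a lower order term, the lower bound conjectured by Blagojevi\'c, Frick, and Ziegler, and determines the asymptotics of the topological Tverberg number whenever $r+1$ is a prime power. The same method solves the $r$-fold van Kampen--Flores problem for all $r$ up to an additive constant, and gives new coverings of the Euclidean ball by sets of small diameter.
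\end{abstract}

\maketitle

\section{Introduction}

Many results on the covering dimension say that a map to a space of low dimension has a large fiber. One of them is the topological central point theorem of Karasev~\cite{kar2012}: If the simplex $\Delta^M$ of dimension $M=(d+1)(r-1)$ is mapped continuously to a $d$-dimensional metric space, then some fiber meets all faces of dimension $d(r-1)$. In~\cite{kar2013} it is deduced, along with the Lebesgue and the Knaster--Kuratowski--Mazurkiewicz theorems, from the cohomology of toric varieties. These arguments work equally well for all $r$.

For maps to $\R^d$ there is a stronger statement behind this theorem. Call a continuous map from a simplicial complex an \emph{almost $r$-embedding} if the images of any $r$ pairwise disjoint faces have no common point. Let $T(r,d)$ be the least $M$ such that $\Delta^M$ has no almost $r$-embedding in $\R^d$. The topological Tverberg theorem~\cite{bss1981,oz1987,vol1996a} asserts that $T(r,d)=(d+1)(r-1)$ when $r$ is a prime power. The same was conjectured for all $r$, and this was disproved by combining the results of \"Ozaydin~\cite{oz1987}, Mabillard and Wagner~\cite{mw2015}, Gromov~\cite{gro2010}, and Blagojevi\'c, Frick, and Ziegler~\cite{fri2015,bfz2019}.

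The question then is what $T(r,d)$ actually is when $r$ is not a prime power. Blagojevi\'c, Frick, and Ziegler~\cite[Conjecture~5.5]{bfz2019} conjectured that $T(r,d)=r(d+1)-1$ for $d>r$. For large $d$, the best lower bound we know of is due to Avvakumov, Karasev, and Skopenkov~\cite{aks2023}:
$$
T(r,d)\ge r(d+1)-r\left\lceil\frac{d+2}{r+1}\right\rceil-1 .
$$
Its slope in $d$ is $r-1+\frac1{r+1}$, which is much closer to the prime power slope $r-1$ than to the conjectured slope $r$.

Our main result, Theorem~\ref{tverberg}, reaches the conjectured slope:
$$
T(r,d)\ge r(d+1)-3r\sqrt d\qquad\text{for every $r$ that is not a prime power.}
$$
When $r+1$ is a prime power this is asymptotically sharp. For example, $T(6,d)=6d+O(\sqrt d)$.

The earlier counterexamples remove multiple points by a higher multiplicity version of the Whitney trick. We do not use it. Instead we take a map with small finite fibers and split these fibers by adding a few new coordinates. The only non-elementary ingredient is an equivariant map constructed in~\cite{aks2023}. In Section~\ref{section:vkf} we apply this technique to arbitrary complexes. In Section~\ref{section:ball} we return to coverings of bounded multiplicity and apply it to the Urysohn widths of the Euclidean ball.

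\section{A Tverberg type counterexample}

All maps below are continuous and all simplicial complexes are finite. The words ``not a prime power'' always refer to an integer with at least two distinct prime divisors, so this integer is at least $6$.

\begin{theorem}
\label{tverberg}
If $r$ is not a prime power, then for every $a\ge 1$ the simplex $\Delta^{ra-1}$ has an almost $r$-embedding in the Euclidean space of dimension $a-1+\lfloor 3\sqrt a\rfloor$. Consequently, $T(r,d)\ge r(d+1)-3r\sqrt d$ for all $d\ge1$.
\end{theorem}

\begin{corollary}
\label{sharp}
If $r$ is not a prime power and $r+1$ is a prime power, that is $r=6,10,12,15,18,22,\ldots$, then
$$
r(d+1)-3r\sqrt d\le T(r,d)\le r(d+1)-1 .
$$
\end{corollary}

\begin{proof}
The upper bound is a known observation. Extend a given map $\Delta^{r(d+1)-1}\to\R^d$ to a simplex with one more vertex. The topological Tverberg theorem gives $r+1$ pairwise disjoint faces whose images have a common point, and at most one of these faces contains the new vertex.
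\end{proof}

We deduce Theorem~\ref{tverberg} from a statement about the $a$-fold join of an $r$-point set. Let $V=\R^{r-1}$ and let $v_1,\ldots,v_r\in V$ be the vertices of a regular simplex inscribed in the unit sphere, so that $\sum v_l=0$ and $\langle v_l,v_{l'}\rangle=-\frac1{r-1}$ for $l\neq l'$. We realize the join as
$$
J=\left\{(t_1v_{l_1},\ldots,t_av_{l_a}) : t_j\ge0,\ \sum t_j=1,\ 1\le l_j\le r\right\}\subset V^a .
$$
Let $\tau:J\to\Delta^{a-1}$ send a point to its weights $(t_1,\ldots,t_a)$. The polyhedron $J$ is a union of $r^a$ simplices, and $\tau$ maps each of them isomorphically onto $\Delta^{a-1}$.

\begin{definition}
A subset of a Euclidean space is called \emph{balanced} if its convex hull contains the origin.
\end{definition}

\begin{theorem}
\label{join}
If $r$ is not a prime power, then there exists a map $\phi:J\to\R^m$ with $m\le 3\sqrt a$ such that no fiber of $(\tau,\phi):J\to\Delta^{a-1}\times\R^m$ is balanced.
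\end{theorem}

\begin{remark}
For an affine $\phi$ one needs $m\ge a/(r-1)$, by Sober\'on's Tverberg theorem with equal coefficients~\cite{sob2015}. The same is true for a continuous $\phi$ if $r$ is a prime power. This was derived in~\cite{bfz2014} from the topological Tverberg theorem by using the weights as additional coordinates, and the next proof is that argument read backwards. See also~\cite{fri2017} for failures of continuous statements of this kind when $r$ is not a prime power.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{tverberg} using Theorem~\ref{join}]
Extend $\phi$ to $V^a$ by the Tietze theorem. Divide the vertices of $\Delta^{ra-1}$ into $a$ blocks of size $r$ and write the barycentric coordinates as $x_{jl}$, with $1\le j\le a$ and $1\le l\le r$. Put
$$
t_j(x)=\sum_l x_{jl},\qquad L(x)=\Big(\sum_l x_{1l}v_l,\ldots,\sum_l x_{al}v_l\Big),\qquad f(x)=\big(t(x),\phi(L(x))\big).
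$$
The map $f$ takes values in $\Delta^{a-1}\times\R^m\subseteq\R^{a-1+m}$.

Suppose that points $x^1,\ldots,x^r$ from pairwise disjoint faces have the same image $(t,z)$. If $t_j>0$ then each of these points uses a vertex of the $j$th block. The block has only $r$ vertices, so every point uses exactly one of them and all of them are used. Hence $L(x^1),\ldots,L(x^r)$ belong to $J$, lie in the fiber of $(\tau,\phi)$ over $(t,z)$, and sum to zero. This contradicts the choice of $\phi$.

For the second claim take $a=d+1-\lfloor3\sqrt d\rfloor$. If $a\le0$ there is nothing to prove. Otherwise $a\le d$ and $a-1+\lfloor3\sqrt a\rfloor\le d$, so $T(r,d)\ge ra\ge r(d+1)-3r\sqrt d$.
\end{proof}

\section{The splitting approach}

The plan for Theorem~\ref{join} is as follows. About $\sqrt a$ generic functions cut the fibers of $\tau$ down to about $\sqrt a$ points. After that we lower the maximal size $N$ of a balanced fiber by one at a time, paying at most two functions for each step. If $r$ divides $N$ then $N$ is not a prime power, and a fiber of size $N$ can be split for a topological reason. If $r$ does not divide $N$ then the barycenter of such a fiber is nonzero, and a balanced fiber is split by the projection to the direction of its barycenter.

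Points of a fiber may collide as the fiber moves, so we count them at a positive scale.

\begin{definition}
For a bounded subset $S$ of a Euclidean space, let $|S|_\epsilon$ be the maximal number of points of $S$ with pairwise distances at least $\epsilon$.
\end{definition}

Here is the main lemma:

\begin{lemma}
\label{splitting}
Let $X\subset\R^n$ be compact, let $g:X\to\R^p$ be a map, and let $Y\subseteq\R^p$ be closed. Assume that $|g^{-1}(y)|_\epsilon\le N$ for every $y\in Y$.

{\rm(a)} If $N$ is not a prime power, then there exists $\psi:X\to\R^2$ such that every fiber $S$ of $(g,\psi)$ lying over $Y$ has $|S|_{10\epsilon}\le N-1$.

{\rm(b)} If the barycenter of any $N$ points from one fiber of $g$ has norm at least $2\epsilon$, then there exists $\psi:X\to\R$ such that every balanced fiber $S$ of $(g,\psi)$ lying over $Y$ has $|S|_{10\epsilon}\le N-1$.
\end{lemma}

Part (a) relies on the following strengthening of \"Ozaydin's theorem, which we take from~\cite[Theorem~2.2]{aks2023}. It is important that the dimension of the complex is not restricted.

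\begin{lemma}[Avvakumov, Karasev, Skopenkov]
\label{equivariant}
Let $N$ be not a prime power and let $Z$ be a simplicial complex with a free simplicial action of the symmetric group $\mathfrak S_N$. Then there exists an $\mathfrak S_N$-equivariant map $\Phi=(\Phi_1,\ldots,\Phi_N):Z\to(\R^2)^N$ that misses the diagonal $\{(w,\ldots,w)\}$.
\end{lemma}

We will use $\Phi$ directly as a new pair of coordinates. For double points this is the familiar way of lifting a map without triple points to an embedding, see~\cite{mel2017}.

\begin{proof}[Proof of Lemma~\ref{splitting}]
Write $S_y=g^{-1}(y)$ and put
$$
Y'=\{y\in Y : |S_y|_{10\epsilon}\ge N\},\qquad X'=g^{-1}(Y').
$$
The $N$-tuples that lie in one fiber and have pairwise distances at least $10\epsilon$ form a compact set. Hence $Y'$ and $X'$ are compact. Over $Y\setminus Y'$ the conclusion holds for any $\psi$, so it suffices to construct $\psi$ on $X'$ and extend it by the Tietze theorem.

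Take $y_0\in Y'$ and points $p_1,\ldots,p_N\in S_{y_0}$ with pairwise distances at least $10\epsilon$. Let $B_i$ be the open ball of radius $\epsilon$ around $p_i$. These balls cover $S_{y_0}$ because $|S_{y_0}|_\epsilon\le N$. By compactness they also cover $S_y$ for all $y$ in a neighborhood $U$ of $y_0$ in $Y'$. Such an $S_y$ meets every $B_i$, because $|S_y|_{10\epsilon}\ge N$. We call the $N$ sets $S_y\cap B_i$ the \emph{clumps} of $S_y$. Two points of $S_y$ are in the same clump if and only if their distance is less than $2\epsilon$. So the clumps, up to numbering, do not depend on our choices.

Now we choose centers of the clumps continuously. The map $c_U:g^{-1}(U)\to\R^n$ that sends the points of $B_i$ to $p_i$ is continuous, is constant on every clump, and moves every point by less than $\epsilon$. Take a partition of unity $\{\rho_U\}$ subordinate to a finite covering of $Y'$ by such neighborhoods. Then
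$$
c(x)=\sum_U\rho_U(g(x))\,c_U(x)
$$
is defined on the whole of $X'$ and has the same three properties. For $y\in U$ let $c_i(y)$ be the value of $c$ on $S_y\cap B_i$. This value is continuous in $y$. Indeed, if $y_\nu\to y$ in $U$, then every limit point of a sequence $x_\nu\in S_{y_\nu}\cap B_i$ lies in $S_y\cap\overline{B_i}=S_y\cap B_i$. The points $c_1(y),\ldots,c_N(y)$ have pairwise distances at least $6\epsilon$.

In both cases $\psi$ will be constant on clumps. If it is not constant on $S_y$, then every level set $S$ of $\psi$ in $S_y$ consists of at most $N-1$ clumps, and therefore $|S|_{10\epsilon}\le N-1$.

(a) Consider the compact set of $N$-tuples in the closed $\epsilon$-neighborhood of $X$ with pairwise distances at least $6\epsilon$. Let $Z$ be the union of those cubes of a fine standard grid in $(\R^n)^N$ that meet this set. If the grid is fine enough then $Z$ consists of tuples of distinct points. So the barycentric subdivision of $Z$ carries a free simplicial action of $\mathfrak S_N$, and Lemma~\ref{equivariant} provides a map $\Phi$. Put
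$$
\psi(x)=\Phi_i(c_1(y),\ldots,c_N(y))\qquad\text{for } x\in S_y\cap B_i .
$$
By the equivariance this does not depend on the numbering of the clumps. Hence $\psi$ is well defined and continuous on $X'$. It is not constant on any $S_y$ with $y\in Y'$, because $\Phi$ misses the diagonal.

(b) The barycenter $b(y)=\frac1N\sum_i c_i(y)$ is a continuous function on $Y'$. Choosing a point in every clump and using the assumption, we see that $|b(y)|>\epsilon$. Put $\psi(x)=\langle c(x),b(g(x))\rangle$. If $\psi$ is constant on $S_y$, then averaging over the clumps shows that its value is $|b(y)|^2$. In this case
$$
\langle x,b(y)\rangle\ge|b(y)|^2-\epsilon|b(y)|>0\qquad\text{for all } x\in S_y,
$$
and no subset of $S_y$ is balanced.
\end{proof}

The process is started by a standard general position argument:

\begin{lemma}
\label{generic}
Let $X\subset\R^n$ be a compact polyhedron and let $g:X\to\R^p$ be piecewise linear. Assume that the polyhedron
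$$
W=\{(x_0,\ldots,x_N)\in X^{N+1} : g(x_0)=\dots=g(x_N)\}
$$
has dimension less than $Nm$. Then for every $\epsilon>0$ there exists $\psi:X\to\R^m$ such that every fiber $S$ of $(g,\psi)$ has $|S|_\epsilon\le N$.
\end{lemma}

\begin{proof}
Triangulate $X$ into simplices of diameter less than $\epsilon/2$, and let $E$ be the finite-dimensional space of maps $X\to\R^m$ that are affine on these simplices. If a tuple from $W$ has pairwise distances at least $\epsilon$, then its points lie in pairwise disjoint simplices. So $\psi(x_0)=\dots=\psi(x_N)$ is a system of $Nm$ independent linear equations on $\psi\in E$. The pairs consisting of such a tuple and a solution $\psi$ form a semialgebraic set of dimension at most $\dim W+\dim E-Nm<\dim E$. Any $\psi$ outside the projection of this set to $E$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{join}]
We need two observations about a fiber $\tau^{-1}(t)$. For both, choose $j$ with $t_j\ge1/a$ and look at the $j$th factor of $V^a$.

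First, the origin is not in the convex hull of a proper subset of $\{v_1,\ldots,v_r\}$. So a balanced set $S\subseteq\tau^{-1}(t)$ contains points with $j$th components $t_jv_1,\ldots,t_jv_r$, and
\begin{equation}
\label{balanced-size}
|S|_{1/a}\ge r .
\end{equation}

Second, take $N$ points of $\tau^{-1}(t)$, where $N$ is not divisible by $r$. The $j$th component of their sum is $t_j\sum_l n_lv_l$, where the integers $n_l$ sum to $N$ and hence are not all equal. At least $r-1$ pairs of them are then distinct, and
$$
\Big|\sum_l n_lv_l\Big|^2=\frac1{r-1}\sum_{l<l'}(n_l-n_{l'})^2\ge1 .
$$
So the barycenter of these $N$ points has norm at least $1/(aN)$.

Put $N_0=\lceil\sqrt a\rceil$ and $\epsilon_N=10^{-N}/(aN_0)$. By descending induction we construct maps $g_N$ on $J$, each consisting of $\tau$ and several real functions, such that
\begin{equation}
\label{invariant}
|S|_{\epsilon_N}\le N\qquad\text{for every balanced fiber $S$ of $g_N$.}
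\end{equation}
The $(N_0+1)$-tuples of points with equal values of $\tau$ form a finite union of $(a-1)$-dimensional simplices, and $a-1<N_0^2$. Hence Lemma~\ref{generic} gives $g_{N_0}$ at the cost of $N_0$ functions.

Suppose that $g_N$ is constructed and $N\ge r$. Let $Y$ be the set of values of $g_N$ with balanced fibers. It is closed by Carath\'eodory's theorem and the compactness of $J$. If $r$ divides $N$, then $N$ is not a prime power and we apply Lemma~\ref{splitting}(a) with $\epsilon=\epsilon_N$. Otherwise we apply Lemma~\ref{splitting}(b), which is possible by the second observation since $2\epsilon_N\le1/(aN)$. Put $g_{N-1}=(g_N,\psi)$. A balanced fiber of $g_{N-1}$ is contained in a balanced fiber of $g_N$, so it lies over $Y$. As $10\epsilon_N=\epsilon_{N-1}$, we obtain~\eqref{invariant} for $N-1$.

The induction ends with a map $g_N=(\tau,\phi)$ for which $N<r$. Since $\epsilon_N\le1/a$, comparing~\eqref{balanced-size} and~\eqref{invariant} shows that this map has no balanced fibers.

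It remains to count the functions. If $N_0<r$ then $m=N_0\le2\sqrt a$. Otherwise, using $r\ge6$,
$$
m=N_0+(N_0-r+1)+\left\lfloor\frac{N_0}r\right\rfloor\le\frac{13}6\left(\sqrt a+1\right)-5<3\sqrt a .
$$
\end{proof}

\section{The van Kampen--Flores theorem}
\label{section:vkf}

Now we replace the simplex by an arbitrary $k$-dimensional complex. In this setting the splitting approach gives the answer for every $r$, up to an additive term that does not depend on $k$.

\begin{theorem}
\label{vkf}
Let $r$ be not a prime power, let $q$ be the least prime power greater than $r$, and let $k\ge1$. Put $D=\left\lfloor\frac{qk}{q-1}\right\rfloor$. Then every $k$-dimensional simplicial complex has an almost $r$-embedding in $\R^{D+1+2(q-r)}$, while some $k$-dimensional complex has no almost $r$-embedding in $\R^D$.
\end{theorem}

\begin{remark}
The dimension obtained in~\cite{aks2023} is $k+\left\lceil\frac{k+3}r\right\rceil$. By Theorem~\ref{vkf} it has the correct slope only when $q=r+1$. For $r=14$, for example, the correct slope is $16/15$ rather than $15/14$.
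\end{remark}

\begin{proof}
Realize the complex $K$ as a polyhedron in some $\R^n$, and choose $\epsilon>0$ so that disjoint faces are at distance at least $10^{q-r}\epsilon$. Since $qk<(q-1)(D+1)$, Lemma~\ref{generic} with a constant $g$ gives a map $K\to\R^{D+1}$ whose fibers have $|S|_\epsilon\le q-1$.

None of the numbers $N=q-1,q-2,\ldots,r$ is a prime power. We apply Lemma~\ref{splitting}(a) for each of them in turn, with $Y$ the whole target space. This adds $2(q-r)$ coordinates, and every fiber of the resulting map has $|S|_{10^{q-r}\epsilon}\le r-1$. Such a fiber cannot meet $r$ pairwise disjoint faces.

The negative part follows from the generalized van Kampen--Flores theorem of Sarkaria and Volovikov~\cite{sar1991,vol1996b}, see also~\cite{bfz2014}: If $q$ is a prime power and $qk\ge(q-1)D$, then the $k$-skeleton of $\Delta^{(q-1)(D+2)}$ has no almost $q$-embedding in $\R^D$. Since $r<q$, it has no almost $r$-embedding either.
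\end{proof}

\section{Coverings of the Euclidean ball}
\label{section:ball}

The Urysohn width $u_k(B^n)$ of the unit Euclidean ball is the infimum of those $w$ for which $B^n$ has a finite covering of multiplicity at most $k+1$ by closed sets of diameter at most $w$. Equivalently, it is the infimum of the largest diameter of a fiber over all maps from $B^n$ to $k$-dimensional polyhedra. Finding it is a metric counterpart of the Alexandrov width theorem discussed in~\cite{kar2013}. Two cases are classical~\cite{sit1958,shch1974}, see also~\cite{akv2012,gou2007}:
$$
u_{n-1}(B^n)=\sqrt{\frac{2n+2}n},\qquad u_k(B^n)=2\quad\text{for } 2k<n .
$$
A product construction, which we recall below, gives
\begin{equation}
\label{product-bound}
u_k(B^n)\le\sqrt{\frac{2r}{r-1}}\qquad\text{for}\quad\frac{r-2}{r-1}\le\frac kn<\frac{r-1}r .
\end{equation}
Both classical cases are equalities in~\eqref{product-bound}, with $r=n+1$ and $r=2$, so one may expect equality in general. It turns out that for $r$ not a prime power and large $n$ the inequality is strict on essentially the whole interval.

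\begin{theorem}
\label{ball}
Let $r$ be not a prime power and let $\frac{r-2}{r-1}<\beta<1$. Then there exists $\delta>0$ such that for all sufficiently large $n$ and all $k\ge\beta n$
$$
u_k(B^n)\le\sqrt{\frac{2r}{r-1}}-\delta .
$$
\end{theorem}

For $\gamma\ge0$ put
$$
Q_\gamma(x,x')=2\langle x,x'\rangle+\gamma\left(|x|^2+|x'|^2\right).
$$

\begin{definition}
A map $F$ defined on a Euclidean space is called \emph{$\gamma$-narrow} if $F(x)=F(x')$ implies $Q_\gamma(x,x')\ge0$.
\end{definition}

The identity map is $\gamma$-narrow, and so is a Cartesian product of $\gamma$-narrow maps. The inequality $Q_\gamma\ge0$ means $|x-x'|^2\le(1+\gamma)(|x|^2+|x'|^2)$. So the fibers of a $\gamma$-narrow map, restricted to the unit ball, have diameter at most $\sqrt{2+2\gamma}$.

Put $\gamma_0=\frac1{r-1}$, where for the moment $r\ge2$ is arbitrary. We use the standard projection of $V$ to a fan of codimension one, as in~\cite{gou2007}. Write $x\in V$ in the unique way as $\sum x_lv_l$ with $\min x_l=0$. Let $x_l$ be a largest coefficient, let $s(x)$ be its difference with the second largest, and put $\pi(x)=x-s(x)v_l$. The map $\pi$ is continuous and positively homogeneous. The largest coefficient of $y=\pi(x)$ is attained at least twice, so the image of $\pi$ is a fan of dimension $r-2$. This coefficient is attained at the index $l$, so $\langle y,v_l\rangle\ge0$. If $x=y+sv_l$ and $x'=y+s'v_{l'}$ have the same image $y$, then
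$$
\langle x,x'\rangle\ge|y|^2-\gamma_0ss',\qquad|x|\ge s,\qquad|x'|\ge s',
$$
and therefore
\begin{equation}
\label{block}
Q_{\gamma_0}(x,x')\ge2|\pi(x)|^2+\gamma_0\big(s(x)-s(x')\big)^2 .
\end{equation}
In particular $\pi$ is $\gamma_0$-narrow. The product of $n-k$ copies of $\pi$ with an identity map proves~\eqref{product-bound}.

\begin{lemma}
\label{narrow}
If $r$ is not a prime power, then for every $a\ge1$ there exist $\gamma\in[0,\gamma_0)$ and a $\gamma$-narrow map from $V^a$ to a polyhedron of dimension at most $(r-2)a+3\sqrt a$.
\end{lemma}

\begin{proof}
The join $J$ lies in the unit sphere of the norm $\|x\|=|x_1|+\dots+|x_a|$, where now $x_j\in V$ are the components of $x\in V^a$. Take $\phi$ from Theorem~\ref{join}, extend it to this sphere, and then extend it to $V^a$ by positive homogeneity. The map
$$
F(x)=(\pi(x_1),\ldots,\pi(x_a),\phi(x))
$$
is positively homogeneous, and its target has the required dimension. Consider the compact set
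$$
P=\{(x,x') : F(x)=F(x'),\ \|x\|+\|x'\|=2\}.
$$
By~\eqref{block} we have $Q_{\gamma_0}\ge0$ on $P$. If $Q_{\gamma_0}(x,x')=0$, then $\pi(x_j)=\pi(x'_j)=0$ and $s(x_j)=s(x'_j)$ for all $j$. In this case $x$ and $x'$ belong to $J$ and lie in one fiber of $(\tau,\phi)$. We are going to move all such pairs slightly closer in angle.

No fiber of $(\tau,\phi)$ on $J$ is balanced. So for every fiber some vector has positive inner product with all its points, and the same vector works for all nearby fibers. A partition of unity on the image of $(\tau,\phi)$ then gives a map $\eta:J\to V^a$ such that $\langle\eta(x),x'\rangle>0$ whenever $x$ and $x'$, possibly equal, lie in one fiber. This property survives a small uniform perturbation, so we may assume that $\eta$ is the restriction of a polynomial map $\eta_0$. The formula $\eta(x)=\|x\|\,\eta_0(x/\|x\|)$, with $\eta(0)=0$, extends it to a positively homogeneous Lipschitz map of $V^a$.

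For small $\lambda>0$ the map $h(x)=x+\lambda\eta(x)$ is a homeomorphism of $V^a$, by the contraction principle. Uniformly on $P$,
$$
Q_{\gamma_0}(h(x),h(x'))=Q_{\gamma_0}(x,x')+2\lambda R(x,x')+O(\lambda^2),
$$
where
$$
R(x,x')=\langle\eta(x),x'+\gamma_0x\rangle+\langle\eta(x'),x+\gamma_0x'\rangle .
$$
By the choice of $\eta$ and compactness, there exists $\kappa>0$ such that $R>\kappa$ at all zeros of $Q_{\gamma_0}$ in $P$. On the compact part of $P$ where $R\le\kappa$, the function $Q_{\gamma_0}$ has a positive lower bound. On the remaining part the right hand side is at least $2\lambda\kappa+O(\lambda^2)$. Hence for small $\lambda$ we have $Q_{\gamma_0}(h(x),h(x'))>0$ on the whole of $P$.

By compactness this remains true with some $\gamma\in[0,\gamma_0)$ in place of $\gamma_0$. By homogeneity $Q_\gamma(h(x),h(x'))\ge0$ whenever $F(x)=F(x')$, that is $F\circ h^{-1}$ is $\gamma$-narrow.
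\end{proof}

\begin{proof}[Proof of Theorem~\ref{ball}]
Fix $a$ so large that
$$
\beta'=\frac{(r-2)a+3\sqrt a}{(r-1)a}<\beta,
$$
and take $\gamma$ from Lemma~\ref{narrow}. Decompose $\R^n$ into an orthogonal sum of copies of $V^a$ and a remainder of dimension less than $(r-1)a$. Use the map from the lemma on every copy and the identity on the remainder. The product is $\gamma$-narrow, and its target has dimension at most $\beta'n+(r-1)a$, which is at most $k$ for large $n$. Hence $u_k(B^n)\le\sqrt{2+2\gamma}$. This number does not depend on $n$ and is less than $\sqrt{2+2\gamma_0}=\sqrt{2r/(r-1)}$.
\end{proof}

\section{Further remarks and problems}

Theorem~\ref{tverberg} does not give the exact value conjectured in~\cite{bfz2019}. The error term comes entirely from Theorem~\ref{join}, where we spend about $a/N$ functions to get fibers of size $N$ and about $N$ more to split them. Can the number of functions in Theorem~\ref{join} be bounded in terms of $r$ alone? This would give $T(r,d)\ge rd-C(r)$.

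Another question concerns the case when neither $r$ nor $r+1$ is a prime power. If $q$ is the least prime power greater than $r$, then Theorem~\ref{tverberg} and the topological Tverberg theorem give
$$
r\le\liminf_{d\to\infty}\frac{T(r,d)}d\le\limsup_{d\to\infty}\frac{T(r,d)}d\le q-1 .
$$
The first gap occurs for $r=14$, where the slope is between $14$ and $15$. The conjectured upper bound $T(r,d)\le r(d+1)-1$ would make Theorem~\ref{tverberg} asymptotically sharp for all $r$ that are not prime powers. An argument for this bound was proposed in the preprint~\cite{fs2020}, and we do not rely on it. Note that in the van Kampen--Flores problem it is $q$, and not $r$, that determines the slope.

It is tempting to use blocks of size $r+1$ in the proof of Theorem~\ref{tverberg}. But then the points of an $r$-tuple from disjoint faces can move inside their fiber, and there is no finite set to split. So going beyond the slope $r$, if this is possible at all, seems to need another idea.

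Finally, the constant $\delta$ in Theorem~\ref{ball} comes from a compactness argument, and we do not know the true asymptotic value of $u_k(B^n)$ already for $4/5<k/n<5/6$.

\begin{thebibliography}{99}

\bibitem{akv2012} A.~Akopyan, R.~Karasev, A.~Volovikov. Borsuk--Ulam type theorems for metric spaces. arXiv:1209.1249.

\bibitem{aks2023} S.~Avvakumov, R.~Karasev, A.~Skopenkov. Stronger counterexamples to the topological Tverberg conjecture. \emph{Combinatorica} 43 (2023), 717--727; arXiv:1908.08731.

\bibitem{bss1981} I.~B\'ar\'any, S.~B.~Shlosman, A.~Sz\H{u}cs. On a topological generalization of a theorem of Tverberg. \emph{J. London Math. Soc.} (2) 23 (1981), 158--164.

\bibitem{bfz2014} P.~V.~M.~Blagojevi\'c, F.~Frick, G.~M.~Ziegler. Tverberg plus constraints. \emph{Bull. London Math. Soc.} 46 (2014), 953--967.

\bibitem{bfz2019} P.~V.~M.~Blagojevi\'c, F.~Frick, G.~M.~Ziegler. Barycenters of polytope skeleta and counterexamples to the topological Tverberg conjecture, via constraints. \emph{J. Eur. Math. Soc.} 21 (2019), 2107--2116; arXiv:1510.07984.

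\bibitem{fri2015} F.~Frick. Counterexamples to the topological Tverberg conjecture. arXiv:1502.00947.

\bibitem{fri2017} F.~Frick. On affine Tverberg-type results without continuous generalization. arXiv:1702.05466.

\bibitem{fs2020} F.~Frick, P.~Sober\'on. The topological Tverberg problem beyond prime powers. arXiv:2005.05251.

\bibitem{gou2007} A.~Gournay. Widths of $l^p$ balls. arXiv:0711.3081.

\bibitem{gro2010} M.~Gromov. Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry. \emph{Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem{kar2012} R.~Karasev. A topological central point theorem. \emph{Topology Appl.} 159 (2012), 864--868.

\bibitem{kar2013} R.~Karasev. Covering dimension using toric varieties. \emph{Topology Appl.} 177 (2014), 59--65.

\bibitem{mw2015} I.~Mabillard, U.~Wagner. Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems. arXiv:1508.02349.

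\bibitem{mel2017} S.~A.~Melikhov. Lifting generic maps to embeddings. The double point obstruction. arXiv:1711.03518.

\bibitem{oz1987} M.~\"Ozaydin. Equivariant maps for the symmetric group. Preprint, University of Wisconsin--Madison, 1987.

\bibitem{sar1991} K.~S.~Sarkaria. A generalized van Kampen--Flores theorem. \emph{Proc. Amer. Math. Soc.} 111 (1991), 559--565.

\bibitem{shch1974} E.~V.~Shchepin. On a problem of L.~A.~Tumarkin. \emph{Soviet Math. Dokl.} 15 (1974), 1024--1026.

\bibitem{sit1958} K.~Sitnikov. \"Uber die Rundheit der Kugel. \emph{Nachr. Akad. Wiss. G\"ottingen, Math.-Phys. Kl. IIa} (1958), 213--215.

\bibitem{sob2015} P.~Sober\'on. Equal coefficients and tolerance in coloured Tverberg partitions. \emph{Combinatorica} 35 (2015), 235--252.

\bibitem{vol1996a} A.~Yu.~Volovikov. On a topological generalization of the Tverberg theorem. \emph{Math. Notes} 59 (1996), 324--326.

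\bibitem{vol1996b} A.~Yu.~Volovikov. On the van Kampen--Flores theorem. \emph{Math. Notes} 59 (1996), 477--481.

\end{thebibliography}

\end{document}
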